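# The optimal systolic inequality for Finsler surfaces of genus two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every reversible Finsler metric on the closed orientable surface of genus two has Holmes–Thompson area at least $3/\pi$ times the square of its systole, and this constant is optimal. As a consequence, a graph embedded in this surface with face-width $k$ has at least $3k^2$ edges.

## 1. Introduction

A *Finsler metric* on a surface is a continuous function on the tangent bundle that restricts to a norm on each tangent plane. Norms are symmetric, so all our metrics are reversible. *Area* means Holmes–Thompson area $\frac1\pi\int|B_x^*|\,dx$, where $B_x^*$ is the dual unit ball. For Riemannian metrics this is the usual area. The *systole* is the least length of a noncontractible loop. By approximation, the optimal constants below are the same for smooth, strongly convex metrics.

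The isosystolic problem asks for the infimum of $\operatorname{area}/\operatorname{sys}^2$ on a given surface.

**Previous results.** For Riemannian metrics the infimum is known on the torus (Loewner), the projective plane (Pu) and the Klein bottle (Bavard). For Finsler metrics it is known on the same three surfaces, and equals $2/\pi$ on each. This is due to Ivanov [Iv] for the projective plane, to Sabourau [Sa] for the torus, and to Cossarini [Co] for the Klein bottle, where it had been conjectured in [SY]. To my knowledge, neither problem has been solved on any closed surface of negative Euler characteristic; see the introduction of [IMV] for a recent account.

In genus two, Katz and Sabourau [KS2] found the optimal constant among nonpositively curved metrics. For all Riemannian metrics, Li [Li] deduced the lower bound $\pi/\operatorname{arcosh}^2 3\approx1.011$ from a theorem of Chodosh and Vikman [CV]. Comparison with John ellipses loses a factor $2/\pi$ and gives about $0.644$ for Finsler metrics. This is the best earlier Finsler bound I know.

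We solve the Finsler problem in genus two.

**Theorem 1.** *Every Finsler metric on the closed orientable surface $S$ of genus two satisfies*
$$\operatorname{area}(S)\ \ge\ \frac3\pi\,\operatorname{sys}(S)^2 .$$
*The constant $3/\pi\approx0.955$ is optimal.*

**Corollary 2.** *If every noncontractible edge loop in a quadrangulation of $S$ has at least $r$ edges, then there are at least $3r^2/4$ faces. A graph cellularly embedded in $S$ with face-width $k$ has at least $3k^2$ edges. These bounds are attained whenever $4\mid r$ and $2\mid k$.*

The Riemannian problem remains open, and Theorem 1 does not improve the Riemannian bound.

**Method.** We start from the idea that drives Judge and Parlier's count of systoles [JP]. In genus two, an arc between distinct Weierstrass points closes up with its image under the hyperelliptic involution to form a noncontractible loop. So the six Weierstrass points are at least $\operatorname{sys}/2$ apart. The idea also appears in [KS1, KS2]. We use it to find six disjoint discs, each of area almost $\operatorname{sys}^2/2\pi$ or more.

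A Finsler metric generally has no isometric involution, and averaging the metric can increase its area. We therefore treat the conformal structure as an unknown. Each conformal structure has a hyperelliptic involution. This gives six disjoint discs whose boundary points the involution moves by almost $\operatorname{sys}/2$ or more (§5). Such discs can still be too small.

The main new step (§4) is a continuous rule that changes the boundary involution of any disc that is too small. Its proof uses cut-and-paste of shortest arcs, as in [JP], and a dismantling argument for cyclic graphs modelled on Adamaszek and Adams [AA]. Schauder's theorem then gives a conformal structure that the rule does not change (§7). Combining Schauder's theorem with the measurable Riemann mapping theorem is a classical device from nonlinear Beltrami equations.

We use standard facts on quasiconformal maps [LV], the Carathéodory kernel theorem [Po], and one systolic result.

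**Ivanov's theorem** [Iv, Theorem 3]. *Every Finsler metric on $\mathbb{RP}^2$ satisfies $\operatorname{area}\ge\frac2\pi\operatorname{sys}^2$.*

## 2. The constant cannot be improved

Take two planar theta graphs, each with three edges of length 1. Each has three boundary cycles of length 2. Join the graphs along these cycles, orientably, by three flat cylinders $(\mathbb R/2\mathbb Z)\times[0,1]$. The result has genus two, four cone points, and transition maps $z\mapsto\pm z+c$. Give it the norm $\max(|dx|,|dy|)$. Its area is $6\cdot2/\pi=12/\pi$.

A loop that meets both graphs has length at least 2. A loop that misses one graph retracts to the other without getting longer, so it has length at least 2 if it is noncontractible. Thus $\operatorname{sys}=2$ and $\operatorname{area}/\operatorname{sys}^2=3/\pi$.

In holomorphic coordinates the norm extends continuously by zero at the cone points. Adding a small multiple of a Riemannian norm gives Finsler metrics whose ratios tend to $3/\pi$.

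## 3. A filling lemma

Write $\|\cdot\|$ for the distance to $0$ in $\mathbb R/2\ell\mathbb Z$.

**Lemma 3.** *Given $\ell>0$ and $\lambda>1$, there is $\alpha>0$ with the following property. Let $B$ be a closed round disc with a Finsler metric and intrinsic distance $d_B$. Suppose that $U:\partial B\to\mathbb R/2\ell\mathbb Z$ is continuous of degree one and that $\|U(x)-U(y)\|\le d_B(x,y)+\alpha$ for all $x,y$. Then $\operatorname{area}(B)\ge 2\ell^2/(\pi\lambda^4)$.*

*Proof.* Put $t=2\alpha/(\lambda-1)$, and take $\alpha$ so small that $3t+\alpha<\ell/2$. Define
$$v(x)=\min\{U(y)+\lambda d_B(x,y):\ y\in\partial B,\ d_B(x,y)\le2t\},$$
using the lift of $U(y)$ nearest to a lift of $U(x)$. The expression being minimized is at least $U(x)+(\lambda-1)d_B(x,y)-\alpha$. Hence $U-\alpha\le v\le U$, and every minimizer is within $t/2$ of $x$.

If $d_B(x,x')\le t$, a minimizer for either point is a competitor for the other, so $\|v(x)-v(x')\|\le\lambda d_B(x,x')$. If $d_B(x,x')\ge t$, the same bound follows from $d_B(x,x')+2\alpha\le\lambda d_B(x,x')$. So $v$ is $\lambda$-Lipschitz and has degree one.

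Sufficiently small rotations of $B$ are $\lambda$-Lipschitz. Averaging a lift of $v$ over them makes $v$ smooth and $\lambda^2$-Lipschitz. Multiply the metric by $\lambda^2$, so that $v$ is 1-Lipschitz.

Attach a collar $\partial B\times[0,1]$ to $B$. Extend $v$ to a smooth circle-valued map $H$ on the collar that is an affine diffeomorphism on the outer circle. Give the collar the norm $|dH|+\beta|\cdot|$, which has area $O(\beta)$. Identify antipodal points of the outer circle to obtain $\mathbb{RP}^2$.

A noncontractible loop in general position crosses the outer circle an odd number of times. At each crossing, $H$ jumps by $\ell$. Between consecutive crossings, the length is at least the distance between the two values of $H$. So the loop has length at least $\ell$.

Enlarging the metric in a thin neighbourhood of the two seams makes it continuous, at arbitrarily small cost in area. Apply Ivanov's theorem and let $\beta\to0$. ∎

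## 4. A continuous rule for changing weights

Fix $0<\ell<\rho$ and a multiple $N\ge100$ of 10. Put $\delta=1/(10N^3)$. Let $\Sigma$ be the simplex of probability vectors on $\mathbb Z/N$, and let $\Delta=\{w\in\Sigma:\text{ all }w_i\ge2\delta\}$. We extend functions on $\mathbb Z/N$ periodically to $\mathbb Z$.

Let $\mathcal D$ be a compact set of symmetric functions $d:(\mathbb Z/N)^2\to(0,\infty)$ satisfying
$$d(i,l)+d(j,k)\le d(i,k)+d(j,l)\qquad(i\le j\le k\le l\le i+N).\tag{1}$$
The diagonal values are also required to be positive.

An *arc* $[i,j]$ has mass $w[i,j]=w_i+\dots+w_j$. It is *light* if its mass is at most $\frac12+\delta$. For $i<j<i+N$ and $w\in\Delta$,
$$w[i,j]+w[j,i+N]\ge1+4\delta.\tag{2}$$

Call $(d,w)\in\mathcal D\times\Delta$ *long* if, whenever $i<j<i+N$ and $d(i,j)<\rho$, one of $[i,j]$ and $[j,i+N]$ is light. This is a closed condition. Informally, it says that points which are antipodal for $w$ are at distance at least $\rho$.

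**Proposition 4.** *There is a continuous map $\mathcal R:\mathcal D\times\Delta\to\Delta$ with the following property. If $(d,w)$ is long and $\mathcal R(d,w)=w$, then there is a nondecreasing $u:\mathbb Z\to\mathbb R$ with $u_{i+N}=u_i+2\ell$ such that*

(a) *$\|u_i-u_j\|\le d(i,j)$ for all $i,j$;*

(b) *$u_j-u_i\le d(i,j)$ whenever $0<j-i<N/10$ and $d(i,j)\le\ell$.*

We first prove a selection lemma.

**Lemma 5.** *Let $X$ be a compact metric space. For $x\in X$ let $K(x)$ be a contractible subcomplex of $\Sigma$, with $K(x')\subset K(x)$ for all $x'$ near $x$. Let $A\subset X$ be closed, let $s_0:A\to\bigcap_xK(x)$ be continuous, and let $\beta>0$. Then $s_0$ extends to a continuous $s:X\to\Sigma$ such that each $s(x)$ lies in $K(x')$ for some $x'$ within $\beta$ of $x$.*

*Proof.* Induct on the number of values of $K(\cdot)$, the empty case being trivial. Let $K$ be a maximal value. The set $Y=\{x:K(x)=K\}$ is closed. Choose $\beta'\le\beta$ such that $K(x)\subset K$ within distance $2\beta'$ of $Y$.

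Apply the induction hypothesis, with $\beta'$, to $\{x:\operatorname{dist}(x,Y)\ge\beta'\}$. The resulting map takes values in $K$ at distance exactly $\beta'$ from $Y$. A contractible finite complex is an absolute retract. So this map, together with $s_0$, extends over $\{x:\operatorname{dist}(x,Y)\le\beta'\}$ with values in $K$. ∎

*Proof of Proposition 4.*

**Step 1: a shortest-cycle problem.** Choose a continuous $c:(0,\infty)\to(0,\infty]$ with $c(t)\ge t$ everywhere, $c(t)=t$ for $t\le\ell$, and $c(t)=\infty$ for $t\ge\rho$. For a long pair $(d,w)$, form a directed graph on $\mathbb Z$ with the following edges.

- *Backward* edges $i\to i-1$ have cost $0$.
- *Forward* edges $i\to j$, for $i<j<i+N$, have cost $c(d(i,j))$ if $[i,j]$ is light, and cost $\infty$ otherwise.

By (2), on the set of long pairs the lightness of $[i,j]$ is locally constant wherever $d(i,j)<\rho$. So all costs are continuous on this set, with values in $[0,\infty]$.

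Pass to the finite quotient graph on $\mathbb Z/N$. Let $2\sigma\in(0,\infty]$ be the minimum of cost divided by winding number, over simple cycles of positive winding number. It depends continuously on the long pair.

If $0<t\le\sigma$ is finite, the reduced costs $\operatorname{cost}(i\to j)-2t(j-i)/N$ have no negative cycle. A shortest-path potential for them gives $u:\mathbb Z\to\mathbb R$ with
$$u_{i+N}=u_i+2t,\qquad u_j-u_i\le\operatorname{cost}(i\to j)\ \text{ on every edge}.\tag{3}$$
The backward edges force $u$ to be nondecreasing. If also $t\le\ell$, then
$$d(i,j)\ge\min\{u_j-u_i,\ 2t-(u_j-u_i)\}\qquad(i\le j\le i+N).\tag{4}$$
Indeed, we may assume that $i<j<i+N$ and $d(i,j)\le\ell$. Then one of the two arcs is light and has cost $d(i,j)$.

Let $X$ be the compact set of long pairs with $\sigma\le\ell$. In Steps 2–4 we fix a point of $X$.

**Step 2: critical edges.** Call an edge *critical* if its image lies on a simple cycle attaining the minimum. Take $t=\sigma$ in (3). Equality then holds on every critical edge. We choose $u$ so that it holds on no other edge. To do this, lower the reduced costs of the noncritical edges slightly, which creates no negative cycle, before taking the potential.

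Call $[i,j]$ *taut* if $d(i,j)\le u_j-u_i$. Critical forward edges are taut. We use two facts.

**(T1)** A light taut arc $[i,j]$ with $u_j-u_i\le\sigma$ is a critical edge.

This holds because its cost is $d(i,j)$, so (3) is an equality.

**(T2)** Suppose that $i\le j\le k\le l$, that $[i,k]$ and $[j,l]$ are taut, and that $u_l-u_i\le\sigma$. Then $d(i,l)=u_l-u_i$ and $u_k>u_j$.

Indeed, (1) gives $d(i,l)+d(j,k)\le(u_l-u_i)+(u_k-u_j)$, and (4) gives the reverse inequality term by term. So $d(i,l)=u_l-u_i$ and $u_k-u_j=d(j,k)>0$.

**Step 3: a simplicial complex.** Define
$$T(i)=\max\{l:\ j\to l\text{ is a critical forward edge for some }j\le i\}.$$
The map $T$ is nondecreasing and commutes with adding $N$. A lifted minimizing cycle runs from $-\infty$ to $+\infty$, so $i<T(i)<i+N$.

Join the classes of $i$ and $j$ in $\mathbb Z/N$ when $i<j\le T(i)$. Equivalently, join them when some critical arc contains both. Let $K\subset\Sigma$ be the clique complex of this graph. It contains the $N$-cycle $C$ formed by the edges $\{i,i+1\}$. We show that $K$ is contractible.

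Start with $V=\mathbb Z$, and delete residue classes one at a time, always keeping $T(V)\subset V$. Suppose that $v\in V\setminus T(V)$, and let $v^+$ be the next element of $V$. Then $v^+\le T(v)$, so $v^+$ is a neighbour of $v$. Moreover, for $j\in V$:

- if $v<j\le T(v)$, then $v^+\le j\le T(v^+)$;
- if $j<v\le T(j)$, then $v^+\le T(j)$.

So the link of $v$ is a cone with apex $v^+$. Deleting the class of $v$ therefore preserves the homotopy type.

Eventually $T(V)=V$. List $V$ in increasing order as $(x_i)$, with $x_{i+n}=x_i+N$. Then $T(x_i)=x_{i+k}$ for some $k\ge1$. If $n\le2k+1$, the remaining complex is a simplex. It remains to prove this inequality.

**Step 4: $n\le2k+1$.** Let $x=x_i$ and $y=x_{i+k+1}$. Since $T(x)<y=T(x_{i+1})$, there is a critical edge $a\to y$ with $x<a\le x_{i+1}$.

*Claim. If $u_y-u_x\le\sigma$, then $u_y-u_x=\sigma$, and there is $b\le x$ such that $u_b=u_x$ and $[y,b+N]$ is taut.*

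The point $x$ is in the image of $T$, so it lies on a lifted minimizing cycle. Follow this cycle from $x$. Let $b\to e$ and $b'\to e'$ be the first two forward edges. The function $u$ is constant along critical backward edges and increases strictly along critical forward edges. Hence
$$b\le x,\qquad u_b=u_x,\qquad b<b'\le e<e',\qquad u_{b'}=u_e.$$
Also $e\le T(x)<y$.

If $e<a$, then $e'\le T(x_{i+1})=y$. Applying (T2) to $[b,e]$ and $[b',e']$ would give $u_e>u_{b'}$, which is false. So $b\le a\le e\le y$. Applying (T2) to $[b,e]$ and $[a,y]$ gives $d(b,y)=u_y-u_x\le\sigma$.

The arc $[b,y]$ is not light, since (T1) would then give $T(x)\ge y$. So $[y,b+N]$ is light, and (3) gives
$$2\sigma-(u_y-u_x)=u_{b+N}-u_y\le d(b,y)=u_y-u_x\le\sigma.$$
Equality must hold throughout. This proves the claim.

By the claim, each of the $n$ differences $u_{x_{i+k+1}}-u_{x_i}$ in a period is at least $\sigma$. Their sum is $2\sigma(k+1)$, so $n\le2k+2$.

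Suppose that $n=2k+2$. Then all the differences equal $\sigma$. The claim, applied to the pair $(y,x+N)$, gives $b''\le y$ such that $u_{b''}=u_y$ and $[x,b'']$ is taut. Since $u_a<u_y$, we have $x<a<b''\le y$. Applying (T2) to $[x,b'']$ and $[a,y]$ gives $d(x,y)=\sigma$.

Thus both $[x,y]$ and $[y,x+N]$ are taut. One of them is light, and hence critical by (T1). This contradicts $T(x)<y$ or $T(y)<x+N$. So $n\le 2k+1$, and $K$ is contractible.

**Step 5: the definition of $\mathcal R$.** There are finitely many simple cycles, and their costs are continuous on $X$. So $K(d',w')\subset K(d,w)$ for all $(d',w')\in X$ near $(d,w)$.

Call $A_a=\{a,\dots,a+N/10-1\}$ a *block*. Let $Z$ be the closed set of pairs $(d,w)\in\mathcal D\times\Delta$ for which some block has mass at least $\frac12+\delta$. Blocks of mass greater than $\frac12$ intersect pairwise. Hence
$$\xi(w)=\frac N{2\pi}\arg\sum_{a\in\mathbb Z/N}\bigl(w(A_a)-\tfrac12\bigr)_+\,e^{2\pi\sqrt{-1}\,a/N}\ \in\ \mathbb R/N\mathbb Z$$
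is defined and continuous on $Z$. It lies within $N/10$ of the initial point of every such block.

Identify $C$ with $\mathbb R/N\mathbb Z$, and put $s_0=\xi+N/2\in C$. This probability vector gives mass zero to every block of $w$-mass greater than $\frac12$.

Apply Lemma 5 to $X$, with $A=X\cap Z$, the $\ell^1$ metric, and $\beta=\delta$. Together with $s_0$, this defines a continuous map $s$ on $X\cup Z$. Extend it to a continuous map $s:\mathcal D\times\Delta\to\Sigma$, and set
$$\mathcal R(d,w)_i=2\delta+(1-2N\delta)\,s(d,w)_i.$$

**Step 6: fixed points.** Suppose that $\mathcal R(d,w)=w$. Then $(d,w)\notin Z$, since otherwise a block of mass greater than $\frac12$ would have mass at most $2N\delta$.

Suppose that $(d,w)\in X$. Then $s=s(d,w)$ lies in $K(d',w')$ for some pair with $|w-w'|_1\le\delta$. Cut $\mathbb R/\mathbb Z$ into consecutive intervals $J_i$ of lengths $s_i$. For some $i,j$, possibly equal, $(J_i+\frac12)\cap J_j$ has length at least $1/N^2$. Both indices are in the support of $s$, so some critical arc $I$ of $(d',w')$ contains both.

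An interval $J\subset\mathbb R/\mathbb Z$ satisfies $|J\cap(J+\frac12)|=(2|J|-1)_+$. Therefore $s(I)\ge\frac12+\frac1{2N^2}$. Since $I$ is light for $w'$, we get
$$\tfrac12+\tfrac1{2N^2}-2N\delta\ \le\ w(I)\ \le\ \tfrac12+2\delta.$$
This contradicts $\delta=1/(10N^3)$. So $(d,w)\notin X$.

If $(d,w)$ is long, it follows that $\sigma>\ell$ and that all blocks are light. Take $t=\ell$ in (3). Then (4) gives (a), and (3) gives (b). ∎

## 5. Six discs for each conformal structure

Write $S=\mathbb D/\Gamma$, where $\mathbb D$ is the unit disc and $\Gamma$ is Fuchsian. Fix a Finsler metric $F$ on $S$, with systole $r$. Let $\operatorname{dist}$ be the lifted distance on $\mathbb D$. Fix $0<\rho<r/2$ and $0<\kappa_0<1$.

Let $\mathcal B$ be the set of $\Gamma$-invariant Beltrami coefficients $\kappa$ with $|\kappa|\le\kappa_0$. It is closed and convex for the $L^2$ norm on $S$. Let $W^\kappa$ be the quasiconformal self-map of $\mathbb D$ with coefficient $\kappa$ that fixes three given boundary points. The set $\mathcal W=\{W^\kappa:\kappa\in\mathcal B\}$ is a compact family of homeomorphisms of $\overline{\mathbb D}$, and $\kappa\mapsto W^\kappa$ is continuous.

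For $W\in\mathcal W$, the Riemann surface $\mathbb D/W\Gamma W^{-1}$ has a hyperelliptic involution. Its lifts are the half-turns about the lifts $\zeta_p(W)$ of the six Weierstrass points. Weierstrass points vary continuously over Teichmüller space, which is simply connected. So we may use a fixed index set $\mathcal P$, on which $\Gamma$ acts freely with six orbits, and each $\zeta_p$ is continuous in $W$.

Let $\iota_p$ be the half-turn about $\zeta_p$, conjugated back by $W$. Its fixed point is $z_p=W^{-1}(\zeta_p)$. Put
$$h_p(x)=\operatorname{dist}(x,\iota_px).$$
Then $h_p\circ\iota_p=h_p$ and $h_{\gamma p}\circ\gamma=h_p$ for $\gamma\in\Gamma$. For $p\ne q$, the element $\iota_q\iota_p\in\Gamma\setminus\{1\}$ sends $\iota_px$ to $\iota_qx$. Therefore
$$h_p+h_q\ge r\qquad(p\ne q).\tag{5}$$
This is the separation of Weierstrass points, in a form that does not require the involution to be an isometry.

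Let $p=1,\dots,6$ represent the orbits.

**Lemma 6.** *For $W\in\mathcal W$ and $p=1,\dots,6$ there are simply connected domains $D_p(W)\Subset\mathbb D$, containing $z_p$, such that:*

(a) *$\iota_pD_p=D_p$, and $h_p>\rho$ on $\partial D_p$;*

(b) *the sets $\gamma D_p$, for $\gamma\in\Gamma$ and $1\le p\le6$, are pairwise disjoint;*

(c) *the Riemann maps $\psi_p:\mathbb D\to D_p(W)$ with $\psi_p(0)=z_p$ and $\psi_p'(0)>0$ depend continuously on $W$, for locally uniform convergence.*

*Proof.* Fix $p$. Put $\Phi_W=(W-\zeta_p)/(1-\bar\zeta_pW)$ and
$$H_W(z)=h_p(\Phi_W^{-1}z)=\operatorname{dist}\bigl(\Phi_W^{-1}(z),\Phi_W^{-1}(-z)\bigr).$$
This function is even, vanishes at $0$, and is jointly continuous in $(W,z)$. As $|z|\to1$, the points $\Phi_W^{-1}(\pm z)$ approach $\partial\mathbb D$ and stay a definite Euclidean distance apart, uniformly in $W$. So there is $R<1$ such that $H_W>r/2$ on $\{|z|\ge R\}$ for all $W$.

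Put $\beta=(r/2-\rho)/4$. Choose $a>0$ such that each $H_W$ oscillates by less than $\beta$ on subsets of $\{|z|\le R\}$ of diameter at most $a$. Cover this disc by $n_0$ closed convex subsets of diameter at most $a$. Let $\varphi_W(z)$ be the distance from $z$ to the circle $|z|=R$ for the length element
$$\Bigl(\frac1{2n_0a}+\frac2{a\beta}\,(\rho+2\beta-H_W)_+\Bigr)|dz|.$$
It is even and jointly continuous. It has two further properties.

(i) If $H_W(z)\le\rho$, then $\varphi_W(z)\ge2$. Indeed, the weight is at least $2/a$ on the disc of radius $a$ about $z$, and this disc misses the circle.

(ii) If a path in $\{H_W>\rho+3\beta\}$ joins $z$ to the circle, then $\varphi_W(z)\le\frac12$. Indeed, the covering sets that meet the path lie in $\{H_W>\rho+2\beta\}$. Their union contains a path from $z$ to the circle of Euclidean length at most $n_0a$.

Let $\Omega_W$ be the component of $\{\varphi_W>1\}$ containing $0$, and set $D_p=\Phi_W^{-1}(\Omega_W)$. The function $\varphi_W$ decreases strictly along shortest paths to the circle. So the complement of $\{\varphi_W>1\}$ in the sphere is connected, and $\Omega_W$ is simply connected. Evenness and (i) give (a).

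Suppose that $W_n\to W$. Every compact connected subset of $\Omega_W$ containing $0$ eventually lies in $\Omega_{W_n}$. Every point of $\partial\Omega_W$ is a limit of points where $\varphi_W<1$, and each of those eventually lies outside $\Omega_{W_n}$. So $\Omega_{W_n}\to\Omega_W$ in the sense of kernel convergence. The same then holds for $D_p$, and the kernel theorem gives (c).

It remains to prove (b). For any $p\in\mathcal P$, let $O_p$ be the component of $\{h_p>\rho+3\beta\}$ that contains the complement of a compact set. Let $C_p$ be the component of $\mathbb D\setminus O_p$ containing $z_p$. Then $\iota_pC_p=C_p$ and $\gamma C_p=C_{\gamma p}$. By (ii), $D_p\subset C_p$. So it suffices to show that the $C_p$ are disjoint.

Each $C_p$ is compact and connected and has connected complement. Its boundary is therefore connected, by unicoherence of the plane. On this boundary $h_p=\rho+3\beta<r/2$. By (5), different boundaries are disjoint. Hence any two of the $C_p$ are disjoint or nested.

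Suppose that $C_q\subset C_p$ with $q\ne p$, and put $\gamma=\iota_q\iota_p$. Then $\iota_qC_p=C_{\gamma p}$, and $\gamma p\ne p$. Both $C_p$ and $\iota_qC_p$ contain $z_q$, so they are nested. Since $\iota_q$ is an involution, they are equal. This contradicts the disjointness of their boundaries. ∎

## 6. Describing a disc by finitely many numbers

The constants in this section do not depend on $\kappa_0$. This will allow us to choose $\kappa_0$ last.

Fix $0<\ell<\rho<r/2$ and $\lambda>1$. Take $\alpha$ from Lemma 3, and put $\varepsilon=\min(\alpha/30,\ell/9)$. Scale the hyperbolic metric $g_0$ so that its norm dominates $F$. Let $A$ be the area of $(S,g_0)$.

Let $\Psi$ be the set of univalent maps $\psi:\mathbb D\to\mathbb D$ whose image projects injectively to $S$. Give it the topology of locally uniform convergence. We measure $|\psi'|$ using $g_0$ in the target, so that $\iint_{\mathbb D}|\psi'|^2\le A$.

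Define $t_0$ by $\log\frac1{20t_0}=\pi A/\varepsilon^2+1$. Choose $0<\eta<\frac12$ with $8\eta A/\varepsilon^2<t_0$. Put
$$B=\{|z|\le1-\eta\},\qquad I_j=\bigl[\tfrac{2\pi j}N,\tfrac{2\pi(j+1)}N\bigr),\qquad x_j=(1-\eta)e^{2\pi\sqrt{-1}\,j/N}.$$
By the Schwarz–Pick lemma, $|\psi'|$ is bounded on $B$, uniformly over $\Psi$. Choose a multiple $N\ge100$ of 10 such that each boundary arc from $x_j$ to $x_{j+1}$ has $\psi^*g_0$-length at most $\varepsilon$, for all $\psi\in\Psi$. Let $d_B$ be the intrinsic distance of $(B,\psi^*F)$.

Define the length of a radial tail by
$$\tau(\theta)=\int_{1-\eta}^1|\psi'(te^{\sqrt{-1}\,\theta})|\,dt.$$
Cauchy–Schwarz gives $\int\tau^2\,d\theta\le2\eta A$. The same estimate for thinner annuli shows that $\tau\in L^2$ depends continuously on $\psi$.

Fix a continuous $\chi:[0,\infty]\to[0,1]$ that equals 1 on $[0,\varepsilon]$ and 0 on $[2\varepsilon,\infty]$. Let $q_j$ be the mean of $\chi(\tau)$ over $I_j$. Define
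$$P_j=\rho\,(2-4q_j)_+,\qquad d^\psi(i,j)=d_B(x_i,x_j)+P_i+P_j+6\varepsilon.$$
Call $j$ *good* if $q_j\ge\frac12$. In that case $P_j=0$.

The matrix $d^\psi$ is continuous in $\psi$. It satisfies (1): shortest paths from $x_i$ to $x_k$ and from $x_j$ to $x_l$ meet, and can be reconnected at a common point. The added terms are the same on both sides of (1).

Let $\mathcal D$ consist of all symmetric matrices satisfying (1) with entries in $[6\varepsilon,(N+6)\varepsilon+4\rho]$. It contains every $d^\psi$. Take $\delta$, $\Delta$ and $\mathcal R$ from §4.

**Lemma 7.** *Let $\psi\in\Psi$ and $w\in\Delta$. If $(d^\psi,w)$ is long and $\mathcal R(d^\psi,w)=w$, then $\psi(\mathbb D)$ has $F$-area at least $2\ell^2/(\pi\lambda^4)$.*

*Proof.* We first show that for each $j$ there are good indices $a\le j<b$ with
$$b-a<N/10,\qquad d_B(x_a,x_b)\le3\varepsilon.\tag{6}$$

For $t\in[t_0,\frac1{20}]$, let $L(t)$ be the $\psi^*g_0$-length of the crosscut $B\cap\{|z-x_{j+1}|=t\}$. Cauchy–Schwarz gives $\int L(t)^2\,dt/t\le\pi A$. By the choice of $t_0$, the set where $L\le\varepsilon$ has $dt/t$-measure at least 1. So it has length at least $t_0$.

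If an index is not good, then $\tau>\varepsilon$ on at least half of its interval. These intervals therefore have total length at most $4\eta A/\varepsilon^2$. The endpoints of the crosscut lie at angles $\pm2\arcsin\frac t{2(1-\eta)}$ from $x_{j+1}$. This function of $t$ has derivative at least 1 and is less than $0.11$.

So the set of $t$ for which some endpoint has an index that is not good has length at most $8\eta A/\varepsilon^2<t_0$. Hence some crosscut of length at most $\varepsilon$ has two good endpoints. Their indices satisfy (6).

Take $u$ from Proposition 4. Interpolate the values $U(x_j)=u_j$ monotonically to obtain a degree-one map $U:\partial B\to\mathbb R/2\ell\mathbb Z$. For a pair as in (6) we have $d^\psi(a,b)\le9\varepsilon\le\ell$. By Proposition 4(b), $U$ varies by at most $9\varepsilon$ on the boundary arc from $x_a$ to $x_b$.

Given $x,y\in\partial B$, choose such arcs containing them, with indices $a,b$ and $a',b'$. If the arcs meet, then $\|U(x)-U(y)\|\le18\varepsilon$.

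Otherwise a shortest path from $x$ to $y$ meets a shortest path from $x_a$ to $x_b$, and also one from $x_{a'}$ to $x_{b'}$. Hence $d_B(x_a,x_{a'})\le d_B(x,y)+6\varepsilon$. By Proposition 4(a),
$$\|U(x)-U(y)\|\le18\varepsilon+d^\psi(a,a')\le d_B(x,y)+30\varepsilon.$$
Now Lemma 3 applies to $(B,\psi^*F)$. ∎

Finally we turn weights into quasiconformal maps. For $(\psi,w)\in\Psi\times\Delta$, put
$$f(\theta)=Nw_j\,\frac{\chi(\tau(\theta))+\delta/8}{q_j+\delta/8}\quad(\theta\in I_j),\qquad m=\frac{f\,d\theta}{2\pi}.$$
Then $m(I_j)=w_j$ and $\delta^2\le f\le\delta^{-2}$. The function $f\in L^2$ is continuous in $(\psi,w)$. Moreover,
$$q_j>\tfrac14\quad\Longrightarrow\quad m\bigl(I_j\cap\{\tau\ge2\varepsilon\}\bigr)\le\delta/2.\tag{7}$$

Let $G_{\psi,w}$ be the self-map of $\mathbb D$ given in polar coordinates by $(t,\theta)\mapsto(t,\int_0^\theta f)$. It is bi-Lipschitz, with Beltrami coefficient $e^{2\sqrt{-1}\,\theta}(1-f)/(1+f)$. This coefficient has modulus at most
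$$\kappa_0:=\frac{1-\delta^2}{1+\delta^2}.$$

## 7. Proof of Theorem 1

Apply §5 with this value of $\kappa_0$. By Lemma 6(b), the Riemann maps $\psi_p$ belong to $\Psi$. For $(W,w^1,\dots,w^6)\in\mathcal W\times\Delta^6$, write $G_p=G_{\psi_p,w^p}$.

**A fixed point.** For $0<t<1$, define a self-map $(\kappa,(w^p))\mapsto(\hat\kappa,(\hat w^p))$ of $\mathcal B\times\Delta^6$ as follows, with $W=W^\kappa$.

- Put $\hat w^p=\mathcal R(d^{\psi_p},w^p)$.
- On $\psi_p(t\mathbb D)$, let $\hat\kappa$ be the Beltrami coefficient of $G_p\circ\psi_p^{-1}$. Extend it $\Gamma$-invariantly to the translates of these six sets, and by zero elsewhere.

This is well defined by Lemma 6(b), and $|\hat\kappa|\le\kappa_0$.

The output depends only on $(W,(w^p))$, and it does so continuously. Indeed, along a convergent sequence in $\mathcal W\times\Delta^6$, the maps $\psi_p$ converge in $C^1$ near $\overline{t\mathbb D}$, and the coefficients of the $G_p$ converge in $L^2$.

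Since $\mathcal W\times\Delta^6$ is compact, we have a continuous self-map of a closed convex set with relatively compact image. Schauder's theorem gives a fixed point. At this point, $W\circ\psi_p\circ G_p^{-1}$ is holomorphic on $t\mathbb D$ for each $p$.

Let $t\to1$, and pass to a convergent subsequence in $\mathcal W\times\Delta^6$. The compositions converge locally uniformly. In the limit, for all six $p$,
$$\mathcal R(d^{\psi_p},w^p)=w^p,\qquad W\circ\psi_p\circ G_p^{-1}\text{ is holomorphic on }\mathbb D.\tag{8}$$

**Each of the six pairs is long.** Fix $p$, and drop it from the notation $\psi_p,w^p,G_p$. The map $W\circ\psi\circ G^{-1}$ is a conformal bijection from $\mathbb D$ onto $W(D_p)$ that sends $0$ to $\zeta_p$. The half-turn about $\zeta_p$ preserves $W(D_p)$. By the Schwarz lemma, it corresponds to $z\mapsto-z$. Consequently
$$\iota_p\,\psi(te^{\sqrt{-1}\,\theta})=\psi(te^{\sqrt{-1}\,\theta^*}),\tag{9}$$
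where $\theta^*$ is defined by $m[\theta,\theta^*]=\frac12$. The involution $\theta\mapsto\theta^*$ preserves $m$.

Suppose that $i<j<i+N$, that $d^\psi(i,j)<\rho$, and that neither $[i,j]$ nor $[j,i+N]$ is light. Parametrize the circle by $m$. The set of $\theta\in I_i$ with $\theta^*\in I_j$ is then an intersection of two intervals, and its mass is at least
$$\min\bigl\{w_i,\ w_j,\ w[i,j]-\tfrac12,\ w[j,i+N]-\tfrac12\bigr\}>\delta.$$
Since $P_i,P_j<\rho$, we have $q_i,q_j>\frac14$. By (7), some such $\theta$ satisfies both $\tau(\theta)<2\varepsilon$ and $\tau(\theta^*)<2\varepsilon$.

For $t\ge1-\eta$, join the points with polar coordinates $(t,\theta)$ and $(t,\theta^*)$ as follows. Go radially to $\partial B$, then along $\partial B$ to $x_i$, then across $B$ to $x_j$, and out again in the same way. By (9),
$$h_p\bigl(\psi(te^{\sqrt{-1}\,\theta})\bigr)\le d_B(x_i,x_j)+6\varepsilon\le d^\psi(i,j)<\rho.$$
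As $t\to1$, these points accumulate on $\partial D_p$, where $h_p>\rho$. This is a contradiction. So $(d^\psi,w)$ is long.

**Conclusion.** By (8) and Lemma 7, each $D_p$ has area at least $2\ell^2/(\pi\lambda^4)$. The six discs embed disjointly in $S$, so
$$\operatorname{area}(S)\ge\frac{12\,\ell^2}{\pi\lambda^4}.$$
Letting $\lambda\to1$ and $\ell\to r/2$ gives $\operatorname{area}(S)\ge3r^2/\pi$. Optimality was shown in §2. ∎

## 8. Proof of Corollary 2

We use the correspondence between square-celled surfaces and Finsler metrics developed in [Co]. Make each of the $n$ faces a unit square with the norm $|dx|+|dy|$. The total area is $4n/\pi$.

The midlines of the squares form closed curves. Since $S$ is orientable, each belongs to a family of parallel curves parametrized by $(0,1)$. Choose one curve from each family, independently and uniformly. A polygonal loop of length $L$ crosses the chosen curves $L$ times on average. A loop with $j$ crossings is homotopic to an edge loop with $j$ edges. So the systole is at least $r$.

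The metric is continuous away from the vertices. It is bounded in the charts obtained by rescaling the angle at each vertex to $2\pi$. So it is dominated by Finsler metrics of arbitrarily close area. Theorem 1 gives $4n/\pi\ge3r^2/\pi$.

The vertex–face incidence graph of a cellularly embedded graph is a quadrangulation with one face for each edge. If the face-width is $k$, its noncontractible edge loops have length at least $2k$. This gives the bound $3k^2$.

For sharpness, let $k$ be even. Scale the surface of §2 by $k$, gluing the cylinders so that the cone points have $x\in k\mathbb Z$. Join the integer points with $x+y$ even by diagonal edges, each of length 1 in the maximum norm. This gives a quadrangulation with $3k^2$ faces whose noncontractible edge loops have length at least $2k$. It is bipartite, by the parity of $y$. So it is the incidence graph of a graph with $3k^2$ edges and face-width $k$. ∎
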